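# Indexing with $k$ errors over constant alphabets: smaller indexes and a matching pointer-machine bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $k\ge2$ and a constant-size alphabet. We give a text index for $k$ mismatches or $k$ edits that has the query time of $k$-errata trees and uses $O(n\log^{k-2\sqrt k+1+\varepsilon}n)$ words. The best previous exponent exceeded $k-2$. The result is one point of a trade-off that reaches linear space when the query time is $O(m+\log^{\lfloor (k+1)^2/4\rfloor+\varepsilon}n+occ)$. The previous exponent for this form of bound was $k^2+k$. We also prove a pointer-machine lower bound with the same exponents along the whole trade-off.

## 1. Introduction

A *$k$-error index* for a text $T$ of length $n$ receives a pattern $P$ of length $m$ and reports the $occ$ fragments of $T$ within distance $k$ of $P$. The distance $\delta$ is Hamming or edit distance. In *dictionary look-up*, the input is a set of strings of total length $n$, and the query reports those within distance $k$ of $P$. Throughout, $k$ and the alphabet size are constants, and space is measured in words.

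### Previous results

The query times below omit an additive $O(m+occ)$.

| Source | Space | Query time |
|---|---|---|
| Cole, Gottlieb, Lewenstein [10] | $n\log^k n$ | $\log^k n\log\log n$ |
| Chan et al. [6] | $n\log^{k-1}n$ | $\log^k n\log\log n$ |
| Kociumaka, Radoszewski [13] (mismatches only) | $n\log^{k-2+\frac{2}{k+2-(k\bmod 2)}+\varepsilon}n$ | $\log^k n\log\log n$ |
| Chan et al. [7] | $n$ | $\log^{k^2+k}n\log\log n$ |

Bibbens, Borevitz and McCauley [5] use function inversion to obtain, for mismatches, linear space and query time $\tilde O(m+\log^{4k}n+occ\cdot\log^{2k}n)$. Thankachan [15] mentions a preprint of Charalampopoulos et al. that improves trade-offs from [5]. I have not seen that preprint. The bound quoted from it is for exact matching and also has an overhead per occurrence.

The pointer-machine lower bound of Cohen-Addad, Feuilloley and Starikovskaya [9] requires $k=\Omega(\sqrt{\log n})$. As noted in [13], it gives nothing for constant $k$. Afshani and Nielsen [1] prove a bound for constantly many wildcards, but it needs a growing alphabet.

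Two questions therefore remained open. How much space does the query time of [10] require? How fast can a linear-space index be, if it spends constant time per occurrence?

### New results

For an integer $k\ge2$ and a real constant $t\ge k$, put
$$s(k,t)=\max_{j\in\{2,\dots,k\}}\Big(k+1-j-\frac tj\Big)\ \le\ k+1-2\sqrt t .$$
All three theorems hold for both distances and for every constant $\varepsilon>0$.

**Theorem 1.** On the word RAM there is a $k$-error index of size $O(n+n\log^{s(k,t)+\varepsilon}n)$ with worst-case query time $O(m+\log^t n\log\log n+occ)$.

For $t=k$, the space exponents compare as follows, omitting $\varepsilon$.

| $k$ | 2 | 3 | 4 | 5 | 6 | 9 | 16 |
|---|---|---|---|---|---|---|---|
| [13] | 0.5 | 1.5 | 2.33 | 3.33 | 4.25 | 7.2 | 14.11 |
| Theorem 1 | 0 | 0.5 | 1 | 1.5 | 2 | 4 | 9 |

For every $t>\lfloor(k+1)^2/4\rfloor$ we have $s(k,t)<0$, so the space is linear.

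For the lower bound we use Chazelle's pointer-machine model [8], strengthened by random accesses. A *$t$-fast pointer structure* is a directed graph of outdegree at most 2, in which each node holds at most one possible answer. Its size is its number of nodes. A query chooses $O(m+\log^t n)$ arbitrary entry nodes and follows edges from them. It must visit a node holding each answer, and it may visit $O(m+\log^t n+occ)$ nodes in total. All other computation is free. The usual pointer machine is the special case with one fixed entry node.

**Theorem 2.** Every dictionary has a $t$-fast pointer structure of size $O(n+n\log^{s(k,t)+\varepsilon}n)$.

**Theorem 3.** For infinitely many $n$ there is a binary dictionary for which every $t$-fast pointer structure has size at least $n\log^{s(k,t)}n/(\log\log n)^{O(1)}$. The same holds for indexing a text over three letters.

Theorems 2 and 3 determine the optimal space exponent of dictionary look-up in this model for every $t\ge k$. In particular, for $k\ge3$ the threshold for linear space is exactly $t=\lfloor(k+1)^2/4\rfloor$, so an exponent quadratic in $k$ is necessary.

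For text indexing the match is across models: Theorem 1 uses the word RAM, and no word-RAM lower bound is claimed. For large $k$ and small outputs, the linear-space index of [5] remains faster than ours.

### The idea

We start from Belazzougui's index for one error [3]. It treats short and long patterns separately. For short patterns it tries edits of the pattern explicitly, and locates each edited pattern in constant time by fingerprints, weak prefix search and one verification. When it stores corrections, it does so only for light trie edges.

At a mismatch between a stored string and the query, at least one of the two letters is light. Over a constant alphabet, the light side can correct the error alone. Each error therefore costs a factor $\log n$ in space *or* in time. The usual analysis of errata trees [10] charges both.

We stop storing corrections after $k-h$ of them. An occurrence that exhausts this budget has at most $h$ other errors, and we find those by Belazzougui's explicit search. The number of searches is then the **sum** $\log^k n+m^h$. The short-pattern index of [13] also divides errors between index and query, but pays a factor of about $m$ for each.

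Finally, as in [13], patterns of length about $m$ need only $O(n/m)$ anchors in the text. The space is thus about $(n/m)\log^{k-h}n$. Choosing $h$ separately for each length scale gives $s(k,t)$.

## 2. Preliminaries

Strings are indexed from 0. Let $L=\lceil\log_2n\rceil$, and assume that $n$ is large. We pad $T$ infinitely in both directions with a new letter $\bot$. The Hamming distance of strings of different lengths is $\infty$.

For a finite string $q$ and an infinite string $x$, let $\mathrm{pd}(q,x)$ be the least distance from $q$ to a prefix of $x$. Let $\Delta=\{(1,1)\}$ for Hamming distance and $\Delta=\{(1,1),(1,0),(0,1)\}$ for edit distance. The standard recurrences give:

* **(P1)** $\mathrm{pd}(wq,wx)=\mathrm{pd}(q,x)$.
* **(P2)** If $q$ is nonempty and $q[0]\ne x[0]$, then $\mathrm{pd}(q,x)=1+\min_{(\eta,\xi)\in\Delta}\mathrm{pd}(q[\eta..),x[\xi..))$.

We use static perfect hashing and the following known tools.

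**Common prefixes and fingerprints.** Store the suffix trees of $T$ and of its reverse, with lowest common ancestor structures, in $O(n)$ space. After $O(m)$ preprocessing of $P$, the longest common prefix (lcp) of a fragment of $P$ and a fragment of $T$ takes $O(1)$ time, in either reading direction [10]. This extends to fragments with $O(1)$ edits, since they consist of $O(1)$ pieces. The Landau–Vishkin algorithm then tests $\delta(P,T[i..j))\le k$ in $O(1)$ time. The Karp–Rabin fingerprint of any prefix of an edited fragment of $P$, or of its reverse, also takes $O(1)$ time, as in [3].

**Range reporting** [2]. A set of $N\le n^{O(1)}$ planar points with coordinates $n^{O(1)}$ can be stored in $O(NL^\varepsilon)$ space, so that a rectangle query takes $O(\log\log n+\text{output})$ time.

**Synchronizing sets** [12]. For $1\le\tau\le n/2$ there is a set $S\subseteq[0,n-2\tau]$ of size $O(n/\tau)$ with two properties.

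* Whether $i\in S$ depends only on $T[i..i+2\tau)$.
* For $0\le i\le n-3\tau+1$, the set $S\cap[i,i+\tau)$ is empty if and only if $T[i..i+3\tau-1)$ has a period at most $\tau/3$.

**Very short patterns** [14]. There is an $O(n)$-space $k$-error index with query time $O(m^k\log\log n+occ)$.

## 3. Searching around anchors

Let $A$ be a set of $N=O(n)$ positions of the padded text, called *anchors*. For $a\in A$, write
$$x_a^+=T[a]\,T[a+1]\cdots,\qquad x_a^-=T[a-1]\,T[a-2]\cdots .$$
For an *offset* $o\in[0,m]$, let $q^+=P[o..m)$ and let $q^-$ be the reverse of $P[0..o)$. We say that $a$ *fits* $o$ if
$$\mathrm{pd}(q^-,x_a^-)+\mathrm{pd}(q^+,x_a^+)\le k.$$

**Proposition 4.** Let $0\le h\le k$ and $1\le M=O(n)$. With $O(NL^{k-h+\varepsilon}M^\varepsilon)$ additional space we can do the following. Given a preprocessed pattern with $m<2M$ and an offset $o$, we list the anchors that fit $o$, each $O(1)$ times, in time $O((L^k+M^h)\log\log n+\text{output})$.

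### 3.1 Parses

A *rule* is a pair $(\alpha,\beta)$ of nonempty strings of length at most $k+1$ with $\alpha[0]\ne\beta[0]$. Its *cost* is $\delta(\alpha,\beta)\ge1$. There are $O(1)$ rules.

A *parse* of $(q,x)$ consists of rules $(\alpha_i,\beta_i)$ and possibly empty strings $u_i$ such that
$$q=u_0\beta_1u_1\cdots\beta_eu_e\qquad\text{and}\qquad u_0\alpha_1u_1\cdots\alpha_eu_e\ \text{ is a prefix of }x .$$
Its cost is the total cost of its rules, which is at least $\mathrm{pd}(q,x)$.

**Lemma 5.** A pair $(q,x)$ has at most one parse with a given sequence of rules. If $\mathrm{pd}(q,x)\le k$, it has a parse of cost $\mathrm{pd}(q,x)$.

*Proof.* The string $u_0$ must be the longest common prefix of $q$ and $x$. Uniqueness follows by induction.

For existence, remove this common prefix using (P1). If $q$ is now empty, we are done. Otherwise take an optimal alignment of $q$ with a prefix of $x$.

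If the alignment has a column of two equal letters, cut just after the first such column. The two parts before the cut are nonempty, have length at most $k+1$, and start with different letters. They form a rule, and we recurse on the remainder.

If there is no such column, then $|q|\le\mathrm{pd}(q,x)$, and the single rule $(x[0..|q|),q)$ suffices. ∎

### 3.2 Rewriting on either side

A *stored rewrite* with rule $(\alpha,\beta)$ at position $p$ replaces an occurrence of $\alpha$ at $p$ by $\beta$. A *query rewrite* replaces an occurrence of $\beta$ at $p$ by $\alpha$.

The following definitions apply separately to each direction, so we omit the signs $\pm$. Put $W=2M+k$ and $D_0=\{x_a:a\in A\}$.

Given $D_g$, let $\mathcal T_g$ be the trie of the length-$W$ prefixes of its strings. We identify nodes with the strings they spell. Each internal node has one *heavy* child, chosen to have the most leaves below it. A position $p<\min(W,|y|)$ of an arbitrary string $y$ is *$g$-light* if $y[0..p)$ is a node of $\mathcal T_g$ and $y[0..p+1)$ is not its heavy child.

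Let $D_{g+1}$ consist of all strings obtained from some $y\in D_g$ by one stored rewrite at a $g$-light position. We build these sets up to $D_{k-h}$.

At a light position, a string either leaves the trie or enters a subtree with at most half as many leaves. So every string has at most $1+\log_2|D_g|$ positions that are $g$-light. By induction this number is $O(L)$, and $|D_g|=O(NL^g)$.

A *type* is a sequence of rules $(\alpha_i,\beta_i)$, $i=1,\dots,e$, of total cost at most $k$, each marked as a *stored step* or a *query step*. Let $\gamma_i$ be the word that step $i$ writes: $\beta_i$ for a stored step and $\alpha_i$ for a query step. Let $g_i$ be the number of stored steps before step $i$. For a fixed type we define two kinds of variant.

* A *stored variant* of $x_a$ results from performing the stored steps in order. Step $i$ is performed at a position $p_i$ that is $g_i$-light in the current string.
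* A *query variant* of $q$ results from performing the query steps in order, at arbitrary positions $p_i$. It is *light* if each of these $p_i$ is $g_i$-light in the current string.

The chosen positions are part of the variant. A rewrite changes the length by at most its cost, so all query-side strings are shorter than $W$.

A stored variant $y$ and a query variant $z$ are *compatible* if $z$ is a prefix of $y$ and
$$p_i+|\gamma_i|\le p_{i+1}\quad(1\le i\le e),\qquad\text{where }p_{e+1}=|z|.\tag{1}$$

**Lemma 6.** For fixed $x_a$, $q$ and type, there is at most one compatible pair. If there is one, then $\mathrm{pd}(q,x_a)$ is at most the cost of the type.

*Proof.* By (1), no rewrite changes or moves a word written earlier on the same side. So $\gamma_i$ occurs at $p_i$ in $y$ for each stored step, and in $z$ for each query step. Since $z$ is a prefix of $y$, condition (1) gives
$$z=u_0\gamma_1u_1\cdots\gamma_eu_e,$$
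with $\gamma_i$ at position $p_i$.

Undoing the query rewrites from right to left gives $q=u_0\beta_1u_1\cdots\beta_eu_e$. Undoing the stored rewrites shows that $x_a$ starts with $u_0\alpha_1u_1\cdots\alpha_eu_e$. This is a parse. It is unique by Lemma 5, and it determines every $p_i$. ∎

Call a pair of types, one per direction, *admissible* if together they have cost at most $k$ and at most $k-h$ stored steps. There are $O(1)$ admissible pairs.

**Lemma 7.** If $a$ fits $o$, then some admissible pair of types has compatible variants in both directions such that either both query variants are light, or there are at most $h$ query steps in total.

*Proof.* By Lemma 5, there are parses for the two directions with total cost at most $k$. Process one and then the other, each from left to right, with a common budget of $k-h$ stored steps.

Before step $i$ of a parse, the current stored string starts with $w\alpha_i$ and the current query string starts with $w\beta_i$, where $w=u_0\gamma_1\cdots u_{i-1}$. The stored string lies in $D_{g_i}$ and $|w|<W$, so $w$ is an internal node of $\mathcal T_{g_i}$. Set $p_i=|w|$. Since $\alpha_i[0]\ne\beta_i[0]$, this position is $g_i$-light in at least one of the two strings.

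If budget remains and $p_i$ is light in the stored string, take a stored step. Otherwise take a query step. Both strings now start with $w\gamma_i$, so the process continues, and it ends with compatible variants.

A query step that is not light can occur only after the budget is exhausted. In that case $k-h$ of the at most $k$ steps are stored, leaving at most $h$ query steps. ∎

### 3.3 The data structure

Fix an admissible pair of types. For every anchor $a$, take every pair $(y^-,y^+)$ of stored variants satisfying those inequalities of (1) that involve only stored positions. Create a point labelled $a$ with these coordinates:

* the ranks of $y^-[0..W)$ and $y^+[0..W)$ among the leaves of their tries;
* the at most $k$ stored positions, each in $[0,W)$.

There are $O(NL^{k-h})$ points.

A query considers every admissible pair of types. If the pair has at most $h$ query steps, it enumerates all $O(M^h)$ pairs $(z^-,z^+)$ of query variants. Otherwise it enumerates the $O(L^k)$ light pairs. It discards pairs that violate an inequality of (1) involving no stored position.

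Each remaining inequality bounds one coordinate of a point. The two prefix conditions define intervals of leaf ranks. So the points compatible with $(z^-,z^+)$ are exactly those in a box, and we report their labels. By Lemmas 6 and 7, this reports exactly the fitting anchors, each at most once per admissible pair.

Three operations remain to be implemented. Let $c=\lceil2k/\varepsilon\rceil$ and $b=\lceil W^{1/c}\rceil$, so that $b^{2k}=O(M^\varepsilon)$.

**Listing light positions.** For every heavy path of $\mathcal T_g$, store its leaf string as an edited text fragment, in $O(1)$ words. Hash each light edge by its heavy path, depth and letter.

Given $z$, start on the root's heavy path and compute the lcp length $p$ of $z$ with its leaf string. If $p=|z|$, stop. Otherwise $p$ is the next light position. Follow the light edge with letter $z[p]$ if it exists, and repeat. This takes $O(L)$ time. We apply it only to strings with at most $k-1$ light rewrites, so enumerating all light variants takes $O(L^k)$ time.

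**Locating a variant.** We use weak prefix search [4] followed by verification, as in [3]. The following simple version suffices.

Compact the trie. For each edge, spanning depths $(d_1,d_2]$, and each $0\le\ell<c$, take the first $b$ multiples of $b^\ell$ in that range, or all of them if there are fewer. Map the length and fingerprint of each corresponding prefix to the lower end of the edge. Choose the fingerprint function to have no collisions among stored prefixes of equal length. The space is $O(b|D_g|)$.

Suppose $z$ is a node of the uncompacted trie. Put $f_\ell=b^\ell\lfloor|z|/b^\ell\rfloor$, and let $v_\ell$ be the nearest explicit node at or below $z[0..f_\ell)$. Then $v_c$ is the root. If $v_{\ell+1}$ has depth at least $f_\ell$, then $v_\ell=v_{\ell+1}$. Otherwise the edge containing $z[0..f_\ell)$ has $d_1\ge f_{\ell+1}>f_\ell-b^{\ell+1}$. That prefix is therefore stored, and one look-up gives $v_\ell$.

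After $c$ steps we have $v_0$ and its interval of leaves. One lcp query against a leaf below $v_0$ verifies the result. If $z$ is not in the trie, then a look-up or this verification fails. The procedure takes $O(1)$ time and is always correct.

**Reporting a box.** Build a $b$-ary tree of height $c$ over $[0,W)$. Call an interval *canonical* if it is the union of consecutive children of one node. Every interval splits into $O(1)$ canonical intervals, and every value lies in $O(b^2)$ of them.

Consider each tuple of canonical intervals, one per position coordinate, that contains a point. Store its points in a planar range reporting structure on the two ranks, and keep the tuples in a hash table. Every point is stored $O(b^{2k})=O(M^\varepsilon)$ times, and a box query becomes $O(1)$ planar queries.

This proves Proposition 4. ∎

## 4. Choosing anchors

This section follows the strategy of [13], which uses synchronizing positions, deviations from periodicity, and a separate structure for nearly periodic occurrences. Lemma 9 makes that strategy work for edits as well.

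**Proposition 8.** Let $L\le M\le n+k$ and $0\le h\le k$. With $O(nM^{\varepsilon-1}L^{k-h+\varepsilon})$ additional space, queries with $M\le m<2M$ take time $O(m+(L^k+M^h)\log\log n+occ)$.

Call an integer $u$ a *hit* if some fragment of the padded text within distance $k$ of $P$ starts within $k$ positions of $u$. Such a fragment contains at most $k$ padding letters, so only $O(1)$ such fragments touch the padding. Hence there are $O(occ+1)$ hits.

We will list only hits, each $O(1)$ times, so that every occurrence starts within $2k$ of a listed hit. This suffices, because we can test the $O(1)$ candidate fragments near each listed hit in constant time. Duplicates are removed with a table of $O(n)$ bits, whose marks are cleared after the query.

### 4.1 Breakpoints

Let $U$ be an infinite string. For a finite or infinite string $y$, define its set of *breakpoints* $\mathrm{Br}_e(y,U)$ as follows. The set is empty if $e<0$ or $y$ is a prefix of $U$. Otherwise, with $\ell$ the lcp length of $y$ and $U$,
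$$\mathrm{Br}_e(y,U)=\{\ell\}\cup\bigcup_{(\xi,\nu)\in\Delta}\Big(\ell+\xi+\mathrm{Br}_{e-1}\big(y[\ell+\xi..),U[\ell+\nu..)\big)\Big).$$
These sets grow with $e$, have size $O(1)$ for $e\le k$, and satisfy
$$\mathrm{Br}_e(wy,wU)=|w|+\mathrm{Br}_e(y,U).\tag{2}$$

**Lemma 9.** If $\mathrm{pd}(q,x)\le e$, then at least one of the following holds.

* **(a)** There are $i\in\mathrm{Br}_e(x,U)$ and $j\in\mathrm{Br}_e(q,U)$ with $\delta(q[0..j),x[0..i))+\mathrm{pd}(q[j..),x[i..))\le e$.
* **(b)** There is a finite prefix $V$ of $U$ with $\delta(q,V)+\mathrm{pd}(V,x)\le e$.

*Proof.* We use induction on $e$. By (P1) and (2), we may remove the longest common prefix of all three strings. If $q$ is now empty, (b) holds with $V$ empty. If both $q[0]$ and $x[0]$ differ from $U[0]$, then (a) holds with $i=j=0$.

Otherwise exactly one of them equals $U[0]$, so $q[0]\ne x[0]$ and $e\ge1$. By (P2), there is $(\eta,\xi)\in\Delta$ such that $q'=q[\eta..)$ and $x'=x[\xi..)$ satisfy $\mathrm{pd}(q',x')\le e-1$.

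Advance $U$ together with the string that agrees with it. That is, put $\nu=\eta$ if $q[0]=U[0]$ and $\nu=\xi$ otherwise, and let $U'=U[\nu..)$. Then
$$\eta+\mathrm{Br}_{e-1}(q',U')\subseteq\mathrm{Br}_e(q,U),\qquad \xi+\mathrm{Br}_{e-1}(x',U')\subseteq\mathrm{Br}_e(x,U).$$
For the agreeing string this follows from (2) and monotonicity in $e$. For the other string it follows from the definition.

Apply the induction hypothesis to $(q',x',U')$. In case (a), restoring the removed letters adds at most 1 to the cost. In case (b), prepend $U[0..\nu)$ to $V$. This adds nothing to the term of the agreeing string and at most 1 to the other term. ∎

### 4.2 Anchors and offsets

Put $\tau=\lfloor M/(3k+3)\rfloor$, and let $S$ be a synchronizing set for $\tau$.

A *run* is a fragment $R=T[r_1..r_2)$ of the unpadded text that has length at least $3\tau-1$, has shortest period $\pi\le\tau/3$, and cannot be extended with that period. By the Fine–Wilf periodicity lemma, distinct runs overlap in fewer than $2\tau/3$ positions. So there are $O(n/M)$ runs, and an interval of length $O(M)$ meets $O(1)$ of them. Let $U_R$ be the two-way infinite string of period $\pi$ that agrees with $T$ on $[r_1,r_2)$.

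The anchor set $A$ contains $S$. For each run it also contains the positions
$$r_2+\mathrm{Br}_k(T[r_2..),U_R[r_2..)),$$
and the mirror-image positions obtained by reading leftwards from $r_1$. Thus $|A|=O(n/M)$. We build Proposition 4 on $A$.

A query chooses $k+1$ disjoint blocks of length $3\tau-1$ in $P$. In every occurrence, some block is aligned without error. We treat each block $B$ separately, and write $P=P'BP''$.

Find one exact occurrence $v_0$ of $B$ in $T$, in $O(m)$ time, and skip the block if there is none. In the analysis below, consider an occurrence of $P$ that aligns $B$ without error at text position $v$. It starts within $k$ of $v-|P'|$.

**Nonperiodic block.** Suppose $v_0+i\in S$ for some $0\le i<\tau$. We query the offset $o=|P'|+i$, and list $a-o$ for each fitting anchor $a$. By the definition of fitting, these are hits. The position $v+i$ is also in $S$ and fits $o$, so the occurrence is covered.

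**Periodic block.** Otherwise $B$ has shortest period $\pi\le\tau/3$, and its occurrence at $v$ lies in a run $R$ with that period. Let $U^+$ be the periodic continuation of $B$ to the right. We query the offsets
$$|P'B|+\mathrm{Br}_k(P'',U^+)$$
and their mirror images on the left, again listing $a-o$ for each fitting anchor. There are $O(1)$ such offsets, and they can be computed in $O(m)$ time.

Apply Lemma 9 on each side of $B$, with $e$ equal to the cost of the alignment on that side. By (2), the text breakpoints measured from the ends of this copy of $B$ are among the anchors stored for $R$.

If (a) holds on either side, the two breakpoints give an anchor $a$ and a queried offset $o$ that it fits. Since $|i-j|\le k$ in (a), the value $a-o$ is within $k$ of $v-|P'|$. So the occurrence is covered.

### 4.3 Nearly periodic occurrences

It remains to cover the occurrences for which (b) holds on both sides. For such an occurrence, the periodic extension of $B$ contains a string $V=V'BV''$ with
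$$\delta(P,V)+e_1+e_2\le k.\tag{3}$$
Here $e_2=\mathrm{pd}(V'',T[v+|B|..))$, and $e_1$ is the analogous quantity for $V'$ on the left. The lengths $|V'|$ and $|V''|$ are within $k$ of $|P'|$ and $|P''|$.

The query tries all $O(1)$ choices of $(|V'|,|V''|,e_1,e_2)$ that satisfy (3). Each is checked in $O(m)$ time by banded dynamic programming.

For a run $R=T[r_1..r_2)$ and $0\le e\le k$, let $\ell_e^+$ be the largest $\ell\le W$ with
$$\mathrm{pd}(U_R[r_2..r_2+\ell),T[r_2..))\le e.$$
Define $\ell_e^-$ symmetrically on the left. For given $e_1,e_2$, put $I_R=[r_1-\ell^-_{e_1},\,r_2+\ell^+_{e_2})$.

The *root* of a periodic string is the least rotation of its shortest period word. For every run $R$ with the same root as $B$, we list all $u$ such that
$$[u,u+|V|)\subseteq I_R\qquad\text{and}\qquad U_R[u..u+|V|)=V.\tag{4}$$

*The occurrence is covered.* By (P1), the position $u=v-|V'|$ satisfies (4). It is within $k$ of $v-|P'|$.

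*Only hits are listed.* The part of $U_R$ on $I_R$ has an alignment with a fragment of the padded text that costs at most $e_1+e_2$ and aligns $R$ with itself. This alignment displaces every position by at most $k$. Restrict it to $[u,u+|V|)$. Then (3) and the triangle inequality show that $u$ is a hit.

*Each hit is listed $O(1)$ times.* A run that yields $u$ lies within distance $W=O(M)$ of $u$, and there are $O(1)$ such runs.

*Retrieval.* Group the intervals $I_R$ by their root $\lambda$ and by $(e_1,e_2)$. Translate each to an interval $[i_1,i_2)$ such that the copies of $\lambda$ start at multiples of $\pi=|\lambda|$ and $0\le i_1<\pi$. Store the points $(i_1,i_2)$ of each group for range reporting. The total space is $O((n/M)L^\varepsilon)$.

Since $\lambda$ is primitive and $|V|\ge\pi$, the string $V$ occurs in the translated $U_R$ exactly at the positions congruent modulo $\pi$ to one value $\varphi\in[0,\pi)$. We obtain the group and $\varphi$ from the run containing the copy of $B$ at $v_0$, which binary search finds in $O(L)$ time. An interval contains an occurrence of $V$ exactly when
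$$\big(i_1\le\varphi\ \text{ and }\ i_2\ge\varphi+|V|\big)\quad\text{or}\quad\big(i_1>\varphi\ \text{ and }\ i_2\ge\varphi+\pi+|V|\big).$$
Two range queries find these intervals. In each of them, the solutions of (4) form a nonempty arithmetic progression, which we list directly.

This proves Proposition 8. ∎

## 5. The trade-off

### Proof of Theorem 1

Assume $\varepsilon<1$. Patterns longer than $n+k$ have no occurrences. For each power of two $M\le n+k$, we handle the lengths $M\le m<2M$ as follows.

If $M^k\le L^t$, we use the linear-space index for very short patterns. One copy serves all such $M$, and its query time is $O(L^t\log\log n+occ)$.

Otherwise $M>L$. Let $j\in\{1,\dots,k\}$ be least with $M^j>L^t$, and apply Proposition 8 with $h=j-1$. Then $L^k+M^h\le2L^t$, which gives the required query time.

The scales with a given $j$ satisfy $M>L^{t/j}$. Their total size is bounded by a geometric series:
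$$\sum_{M>L^{t/j}}O\big(nM^{\varepsilon-1}L^{k+1-j+\varepsilon}\big)=O\big(nL^{k+1-j-t/j+(t+1)\varepsilon}\big).$$
Since $t\ge2$, the exponent for $j=1$ is at most the exponent for $j=2$. Sum over $j$, add the shared $O(n)$ space, and rescale $\varepsilon$. ∎

### Proof of Theorem 2

We treat the $N_\ell$ dictionary strings of each length $\ell\ge1$ separately. A query consults the lengths within $k$ of $m$, or only $\ell=m$ for Hamming distance.

Represent a dictionary string $X$ by $x=X\bot^\infty$, and the pattern by $q=P\bot^{k+1}$. Then $\mathrm{pd}(q,x)\le k$ if and only if $\delta(P,X)\le k$. The only nontrivial case is the forward direction for edits. There, some $\bot$ of $q$ is matched, so the aligned prefix of $x$ contains all of $X$. Erasing every $\bot$ from both strings does not increase their edit distance.

Use the construction of Section 3 in one direction only, with these strings $x$ as $D_0$ and with $M=\ell+k+1$. Lemmas 5–7 hold for arbitrary strings. Take the largest $h\le k$ with $\ell^h\le L^t$.

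There is now a single rank coordinate, so we replace each planar structure by a linked list sorted by rank. A box consists of $O(1)$ contiguous sublists. A query therefore uses $O(L^k+M^h)=O(L^t)$ entry nodes and visits $O(L^t+occ)$ nodes.

The size for length $\ell$ is $\ell N_\ell\cdot O(\ell^{\varepsilon-1}L^{k-h})$. The second factor is $O(1)$ if $h=k$. Otherwise $\ell>L^{t/(h+1)}$, and the factor is $O(L^{s(k,t)+t\varepsilon})$ as above. Since $\sum_\ell\ell N_\ell=n$, rescaling $\varepsilon$ proves the theorem. ∎

## 6. The lower bound

We prove Theorem 3 by applying Chazelle's counting method [8] to a constant-weight code in the style of Graham and Sloane [11].

**The dictionary.** Fix $j\in\{2,\dots,k\}$ attaining $s(k,t)$, and put $r=k-j$. Let $d$ be large, and choose a prime $p$ with
$$(d\log^2d)^{t/j}\le p\le2(d\log^2d)^{t/j}.$$
Since $t\ge j$, we have $p\ge2d$.

Classify the $d$-element subsets $X$ of $\mathbb F_p$ by their power sums $\sum_{a\in X}a^i$ for $i=1,\dots,r$. Let $\mathcal F$ be a largest class, so that $|\mathcal F|\ge\binom pd/p^r$. The dictionary consists of the characteristic vectors of the sets in $\mathcal F$.

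Its total length is $n=p|\mathcal F|$, which lies between $2^d/p^r$ and $p^{d+1}$. Hence
$$L=\Omega(d),\qquad L=O(d\log d),\qquad p+L^t=o(p^j).\tag{5}$$

**The queries.** The patterns are the characteristic vectors of the $(d-k)$-element sets $Q\subseteq\mathbb F_p$. A set $X\in\mathcal F$ answers $Q$ if and only if $Q\subseteq X$.

For Hamming distance this is immediate. For edit distance, $X$ has $k$ more ones than $Q$, so each of the $k$ edits must add a one. This rules out deletions. The lengths are equal, so it also rules out insertions. All edits are therefore substitutions of 1 for 0.

**Two answers share few queries.** Distinct $X,Y\in\mathcal F$ satisfy $|X\setminus Y|>r$. Otherwise the disjoint sets $X\setminus Y$ and $Y\setminus X$ would have the same size $u$, with $1\le u\le r<p$, and the same first $u$ power sums. By Newton's identities they would be the root sets of the same polynomial, a contradiction.

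So $|X\cap Y|\le d-r-1$. The number of queries answered by both $X$ and $Y$ is at most
$$\binom{d-r-1}{d-k}=\binom{d-r-1}{j-1}\le d^{j-1}.\tag{6}$$

**Outputs are large.** Let $\omega(Q)$ be the number of answers to $Q$. Then $\sum_Q\omega(Q)=|\mathcal F|\binom dk$, so the average is
$$\bar\omega\ \ge\ \frac{\binom pd\binom dk}{p^r\binom p{d-k}}=\frac{\binom{p-d+k}{k}}{p^r}=\Omega(p^j).$$
Call $Q$ *rich* if $\omega(Q)\ge\bar\omega/2$. Rich queries contribute at least half of the sum:
$$\sum_{Q\text{ rich}}\omega(Q)=\Omega(|\mathcal F|d^k).\tag{7}$$

**Counting nearby nodes.** Consider a $t$-fast pointer structure with $Z$ nodes. For some integer constant $C\ge1$, a query with $\omega$ answers uses at most $K=C(p+L^t)$ entry nodes and visits at most $K+C\omega$ nodes.

Call two nodes *close* if both can be reached from a common node by paths of length at most $16C$. Since the outdegree is at most 2, there are $O(Z)$ close pairs.

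Take a rich query. By (5), it has $\omega\ge2K$ once $d$ is large. Its visited nodes are spanned by a forest of at most $K$ out-trees, with at most $2C\omega$ nodes in total. Mark one visited node for each answer, and list the marked nodes of each tree in depth-first order.

There are at least $\omega-K\ge\omega/2$ consecutive pairs in these lists. Their tree distances sum to at most $4C\omega$, because a depth-first tour traverses every edge twice. At most $\omega/4$ of these pairs have distance greater than $16C$. So the query yields at least $\omega/4$ close pairs, each holding two distinct answers to it.

By (6), a given close pair arises in this way for at most $d^{j-1}$ queries. Together with (7), this gives $Zd^{j-1}=\Omega(|\mathcal F|d^k)$. Therefore
$$Z=\Omega\Big(\frac np\,d^{\,k+1-j}\Big)=\Omega\Big(\frac{n\,d^{\,k+1-j-t/j}}{\log^{2t/j}d}\Big)\ \ge\ \frac{n\log^{s(k,t)}n}{(\log\log n)^{O(1)}},$$
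where the last step uses (5).

**Texts.** Concatenate the dictionary strings, placing the separator $\#^{k+1}$ between them and at both ends. Replace each pattern $q$ by $\#^{k+1}q\,\#^{k+1}$.

In any occurrence, at least one $\#$ from each end of the pattern is matched. The two matched text positions are $p\pm O(k)$ apart, so they lie in consecutive separators. These enclose the vector of a single set $X$. Restrict the alignment to the part between the two matched positions and erase every $\#$. This shows that the vectors of $Q$ and $X$ have edit distance at most $k$, so $Q\subseteq X$.

Conversely, for each $X\supseteq Q$, the vector of $X$ with its two separators is an occurrence. Thus $occ=\Theta(\omega(Q))$. Marking the nodes that hold these particular occurrences, the same argument applies with different constants. ∎

## References

1. P. Afshani, J. S. Nielsen. Data structure lower bounds for document indexing problems. ICALP 2016.
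2. S. Alstrup, G. S. Brodal, T. Rauhe. New data structures for orthogonal range searching. FOCS 2000.
3. D. Belazzougui. Improved space-time tradeoffs for approximate full-text indexing with one edit error. Algorithmica, 2015. arXiv:1103.2167.
4. D. Belazzougui, P. Boldi, R. Pagh, S. Vigna. Fast prefix search in little space, with applications. ESA 2010.
5. J. Bibbens, L. Borevitz, S. McCauley. Space-efficient text indexing with mismatches using function inversion. STOC 2026. arXiv:2604.01307.
6. H.-L. Chan, T.-W. Lam, W.-K. Sung, S.-L. Tam, S.-S. Wong. Compressed indexes for approximate string matching. Algorithmica, 2010.
7. H.-L. Chan, T.-W. Lam, W.-K. Sung, S.-L. Tam, S.-S. Wong. A linear size index for approximate pattern matching. J. Discrete Algorithms, 2011.
8. B. Chazelle. Lower bounds for orthogonal range searching: I. The reporting case. J. ACM, 1990.
9. V. Cohen-Addad, L. Feuilloley, T. Starikovskaya. Lower bounds for text indexing with mismatches and differences. SODA 2019.
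10. R. Cole, L.-A. Gottlieb, M. Lewenstein. Dictionary matching and indexing with errors and don't cares. STOC 2004.
11. R. L. Graham, N. J. A. Sloane. Lower bounds for constant weight codes. IEEE Trans. Inform. Theory, 1980.
12. D. Kempa, T. Kociumaka. String synchronizing sets: sublinear-time BWT construction and optimal LCE data structure. STOC 2019.
13. T. Kociumaka, J. Radoszewski. Space-efficient $k$-mismatch text indexes. SODA 2026. arXiv:2510.26264.
14. T.-W. Lam, W.-K. Sung, S.-S. Wong. Improved approximate string matching using compressed suffix data structures. Algorithmica, 2008.
15. S. V. Thankachan. Tiny suffix arrays. arXiv:2610.35543, 2026.
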